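\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheoremstyle{colon}{8pt}{8pt}{\itshape}{}{\bfseries}{:}{ }{}
\theoremstyle{colon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{corC}{Corollary C}
\newenvironment{pf}[1][Proof]{\par\noindent{\bf #1:} }{\hfill$\Box$\par\medskip}
\newcommand{\C}{{\bf C}}
\newcommand{\R}{{\bf R}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\F}{{\bf F}}
\newcommand{\bD}{{\bf D}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cU}{{\cal U}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cE}{{\cal E}}
\newcommand{\Hol}{\operatorname{Hol}}
\newcommand{\ord}{\operatorname{ord}}
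\newcommand{\ex}{\operatorname{ex}}

\begin{document}

\begin{center}
{\LARGE Holomorphic discs and log discrepancies\\[4pt] of isolated singularities}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Mumford \cite{Mu} proved in 1961 that a normal surface singularity with simply connected link is a smooth point. In higher dimensions the topology of the link says much less, as Brieskorn's singularities bounded by spheres show \cite{Br}. But the link also carries a canonical contact structure \cite{Va}, and pseudo-holomorphic curves have shown that this structure retains a good deal of algebraic geometry. Ustilovsky \cite{Us} used contact homology to separate infinitely many Brieskorn spheres. Related computations have since been made for other weighted homogeneous singularities, for example in \cite{EL}. This leads to the problem of finding the invariants of a general isolated singularity which are determined by its contact link.

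The basic invariants in birational geometry are the discrepancies. Let $(Z,o)$ be a normal isolated complex singularity of dimension $n\geq 2$ such that $K_Z$ is $\Q$-Cartier. Let $F$ be a prime divisor lying over $o$ on a resolution $\pi:X\to Z$. Its {\em log discrepancy} $A(F)$ is one plus the coefficient of $F$ in $K_X-\pi^*K_Z$. The singularity is {\em klt} if $A(F)>0$ for all $F$, {\em canonical} if $A(F)\geq 1$ for all $F$, and {\em terminal} if $A(F)>1$ for all $F$ \cite{KM}. We identify divisors which define the same valuation, and put
\begin{equation}
e_Z(\alpha)=\#\{F;\ F\mbox{ lies over }o,\ A(F)=\alpha\}\in\{0,1,2,\dots,\infty\}.
\end{equation}
For a klt singularity, the least $\alpha$ with $e_Z(\alpha)\neq 0$ is the minimal log discrepancy.

The main general result on our problem is due to McLean \cite{Mc1}. He expressed the minimal discrepancy of an isolated canonical singularity through the indices of Reeb orbits, and concluded that it is a contact invariant. For Fano cone singularities, the relation with Reeb orbits was developed further by Li and Zhou \cite{LZ}. These results locate the first nonzero value of $e_Z$, but do not determine that value. For quotient singularities with a crepant resolution, McLean and Ritter \cite{MR} obtained the McKay correspondence from Floer theory. For hypersurfaces, more is known \cite{Mc2} or conjectured \cite{BFLN} if one also remembers the embedding of the link in the sphere. In this article we show that the abstract contact link determines the whole function $e_Z$.

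\begin{thmA}
Let $(Z,o)$ and $(Z',o')$ be isolated klt singularities of dimension $n\geq 2$ with contactomorphic links. Then $e_Z(\alpha)=e_{Z'}(\alpha)$ for every $\alpha$.
\end{thmA}

No torus action, smoothing or crepant resolution is assumed. The following special cases are immediate.

\begin{corB}
The contact link of an isolated klt singularity determines
\begin{itemize}
\item[(i)] the number of divisors which compute the minimal log discrepancy;
\item[(ii)] the number of crepant divisors, and the number of exceptional divisors of a terminalization, that is, of divisors with $A(F)\leq 1$;
\item[(iii)] in the terminal case, Shokurov's difficulty \cite{Sh}, that is, the number of divisors with $A(F)<2$.
\end{itemize}
\end{corB}

We also obtain a statement in the spirit of Zariski's multiplicity question, in which the link is not embedded.

\begin{corC}
Let $f,g:(\C^{n-1},0)\to(\C,0)$ have isolated critical points. If the links of the hypersurfaces $xy=f(z)$ and $xy=g(z)$ are contactomorphic, then $f$ and $g$ have the same multiplicity.
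\end{corC}

The contact structure is essential here. For odd coprime integers $1<p<q$, the link of $xy=z_1^p+z_2^q$ is diffeomorphic to $S^5$ \cite{Br}. The minimal log discrepancy is always $2$, while $e_Z(2)=p-1$ (see section 6).

Let us describe the proof, which uses no Reeb dynamics. Ein, Musta\c{t}\u{a} and Yasuda \cite{EMY} interpreted log discrepancies as codimensions in the space of formal arcs. We work instead with holomorphic discs through the singular point; spaces of such discs were studied by Koll\'ar and N\'emethi \cite{KN}. The divisors that we want to count correspond to the top dimensional families of discs. A contactomorphism allows us to replace the complex structure of $Z$ by that of $Z'$ in an arbitrarily small neighborhood of $o$, keeping the symplectic form. Take a disc in $Z$ and make it rigid by a boundary condition. After the replacement it turns into finitely many discs through $o'$, which we count modulo $2$. Now put $Z$ back in a still smaller neighborhood. The result is homotopic to the structure we started from. Hence the two counts are inverse to each other, and the numbers of top dimensional families agree.

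There are two difficulties. First, the exceptional locus of a resolution may contain spheres of any Chern number. We avoid them by taking limits in the singular space, where the symplectic form is exact. The second difficulty is the price of the first remedy: a disc in one top dimensional family may now be a limit of discs in another. We show that this happens only in real codimension two. For this purpose we place the singular space of discs inside a smooth Banach manifold in which it is defined by finitely many equations. This is an analytic form of the finite dimensional model of Grinberg--Kazhdan and Drinfeld \cite{GK}, \cite{Dr}.

Section 2 introduces the discs and proves a compactness lemma. Section 3 treats boundary conditions, and section 4 contains the codimension two statement. In section 5 we define the count and prove its composition law. Theorem A and Corollary C are proved in section 6.

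\section{Holomorphic discs through a singular point}

Let $Z$ and $Z'$ be as in Theorem A. Replacing $Z'$ by its complex conjugate if necessary, we assume that the contactomorphism preserves the coorientation.

Embed $(Z,o)$ in $(\C^N,0)$. Let $I$ be its complex structure, and put
\begin{equation}
\rho=|z|^2,\qquad \lambda=-d\rho\circ I,\qquad \omega=d\lambda .
\end{equation}
The Liouville vector field $V$ is the gradient of $\rho$ for the K\"ahler metric of $\omega$. It has no zeros on a punctured neighborhood of $o$, and $d\rho(V)\leq\rho$. So its flow identifies a punctured neighborhood with a neighborhood of the negative end of the symplectization of the link $M$,
$$Y=\R\times M,\qquad \lambda=e^s\vartheta,$$
where $\vartheta$ is a contact form. The same applies to $Z'$, and the contactomorphism lifts to a diffeomorphism of symplectizations preserving $\lambda$. Let $\hat Y=Y\cup\{o\}$ be obtained by adding one point at the negative end. Near $o$ we now have two complex structures $I,I'$ and two functions $\rho,\rho'$, with $\lambda=-d\rho\circ I=-d\rho'\circ I'$. Fix also a compatible structure $J_{cyl}$ on $Y$ with $\lambda=-d(e^s)\circ J_{cyl}$.

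\begin{definition}
An $\omega$-compatible almost complex structure $J$ on $Y$ is admissible of kind $Z$ if $J=J_{cyl}$ for $s\geq 0$ and $J=I$ near $o$. We say that $J$ is standard on a neighborhood of $o$ where it equals $I$. Structures of kind $Z'$ are defined in the same way with $I'$.
\end{definition}

Everything below is symmetric in $Z$ and $Z'$, and we give the notation for $Z$. Fix a resolution $\pi:X\to Z$ which is an isomorphism outside $o$, such that $\pi^{-1}(o)=E=\bigcup E_i$ is a simple normal crossing divisor. If $J$ is of kind $Z$, then $Y\cup E$ is an almost complex manifold, which we still denote by $X$. Fix $p>2$. The letter $\Sigma$ stands for a finite disjoint union of closed discs, with at most one marked interior point $z_0$.

\begin{definition}
A $J$-disc is a continuous map $v:\Sigma\to\hat Y$ such that $v^{-1}(o)$ is a finite subset of the interior, $v$ is $J$-holomorphic outside this set, and $v$ is of class $W^{1,p}$ near $\partial\Sigma$. The points of $v^{-1}(o)$ are called passes.
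\end{definition}

A $J$-disc lifts uniquely to a holomorphic map $\tilde v:\Sigma\to X$. At a pass, let $k_i\geq 0$ be the order of contact of $\tilde v$ with $E_i$. The {\em type} $\tau$ of the pass consists of the vector $(k_i)$ and the connected component of
$$\bigcap_{k_i>0}E_i\ \setminus\ \bigcup_{k_i=0}E_i$$
which contains its image. We put
\begin{equation}
|\tau|=\sum k_i,\qquad A(\tau)=\sum k_iA(E_i),\qquad w(v)=\sum_{\rm passes}\big(A(\tau)-|\tau|\big).
\end{equation}
Thus $w(v)$ is the intersection number of $\tilde v$ with $K_X-\pi^*K_Z$. Since $Z$ is klt, $A(\tau)>0$, and the number $t_Z(\alpha)$ of types with $A(\tau)=\alpha$ is finite.

\begin{lemma}\label{chern}
(i) There is a homomorphism $\chi:H_1(Y;\Z)\to\Q/\Z$ whose value on a small loop around a pass of type $\tau$ is $A(\tau)$ mod $\Z$, for every admissible structure of either kind.

(ii) Let $u$ be a $J$-disc and $v$ a $J^*$-disc. Suppose that they are $C^0$-close near $\partial\Sigma$, in a region where $J=J^*$. Identify the pull-backs of the tangent bundles by $\tilde u$ and $\tilde v$ near $\partial\Sigma$. Then the first Chern number of the second bundle relative to the first is $w(u)-w(v)$.
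\end{lemma}

\begin{pf}
The algebraic local fundamental group of a klt singularity is finite \cite{Xu}. Hence $H^1(Y;\Z)=0$. Choose $m$ such that $mK_Z$ and $mK_{Z'}$ are Cartier. For $J$ of kind $Z$, extend a generator of $mK_Z$ to a nowhere vanishing section $\sigma$ of the $m$-th power of the canonical bundle of $(Y,J)$. On $X$ it has order $m(A(E_i)-1)$ along $E_i$. Do the same for kind $Z'$. Compatible structures form a contractible space and $H^1(Y;\Z)=0$, so all these trivializations are homotopic. This gives (ii).

Given a loop, choose a trivialization $\kappa$ of the canonical bundle along it, and let $\chi$ be $1/m$ times the winding number of $\sigma/\kappa^m$. Around a pass we can take a $\kappa$ which extends over the disc in $X$. Then $\chi=A(\tau)-|\tau|$, which gives (i).
\end{pf}

For the rest of sections 2--5, fix a class in $\Q/\Z$ which contains $A(\tau)$ for some type $\tau$ of $Z$ or $Z'$. Let $\beta$ be the least such value $A(\tau)$ in this class, taking the types of both singularities into account.

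\begin{definition}
A disc $v$ is allowed if its marked point, when there is one, is a pass with $A(\tau)\equiv\beta$ mod $\Z$, and every unmarked pass has $A(\tau)\in\Z$. Its excess is
\begin{equation}
\ex(v)=\sum_{\rm marked}\big(A(\tau)-\beta\big)+\sum_{\rm unmarked}\big(A(\tau)-1\big).
\end{equation}
Each summand is a nonnegative integer. We call an allowed disc minimal if $\ex(v)=0$.
\end{definition}

We use two standard facts about the linearized Cauchy--Riemann operator $D_v:W^{1,p}\to L^p$. On a compact surface $\Omega$ without closed components, and with no boundary condition, it has a bounded right inverse. So the holomorphic maps of class $W^{1,p}$ form a separable Banach manifold $\Hol(\Omega,X)$; see \cite{MS} for the analytic setting. Secondly, $D_v$ has the Runge property \cite{La}, \cite{Ma}: if $\Delta_j$ are disjoint closed discs in the interior of $\Sigma$, then the solutions of $D_v\eta=0$ on $\Sigma$ are dense in the solutions on $\bigcup\Delta_j$.

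\begin{lemma}\label{strata}
The allowed $J$-discs with a prescribed list of types form a submanifold of $\Hol(\Sigma,X)$, called a stratum, of real codimension
\begin{equation}\label{codim}
2\sum|\tau|-2\,\#\{\mbox{unmarked passes}\}.
\end{equation}
If $\Delta$ is a small closed disc around one pass, then the restriction map from the stratum to the corresponding stratum over $\Delta$ has a differential with dense image.
\end{lemma}

\begin{pf}
Near each pass, compose a nearby map with a local equation of $E_i$, and factor the result into a unit and a monic polynomial of degree $k_i$. By the Runge property, the coefficients of all these polynomials define a submersion. The stratum is given by requiring the polynomials at each pass to be $(z-a)^{k_i}$ with a common $a$, where $a=z_0$ at the marked pass. This proves (\ref{codim}). A dense subspace meets a closed subspace of finite codimension in a dense subspace, which proves the last statement.
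\end{pf}

We say that admissible structures $J_k$ {\em converge} to an admissible $J$ if they converge in $C^\infty$ on compact subsets of $Y$, and there is a neighborhood $B$ of $o$ on which $J$ is standard such that, on each compact subset of $B\setminus\{o\}$, $J_k=J$ for large $k$. The kind of $J_k$ may differ from that of $J$.

\begin{lemma}\label{interior}
Suppose that $J_k$ converges to $J$, and let $v_k$ be allowed $J_k$-discs. Suppose that on a closed collar $\Gamma$ of $\partial\Sigma$ they are bounded in $W^{1,p}$ and take values in a fixed compact subset of $Y$. Then a subsequence converges uniformly to an allowed $J$-disc $v$. The convergence is smooth on compact subsets of the interior which contain no pass of $v$.
\end{lemma}

\begin{pf}
Say $J$ is of kind $Z$, and put $B_c=\{\rho<c\}\subset\hat Y$. We begin with an inequality, as in \cite[Lemma 7.2]{AS}. Suppose that $J_k=I$ near $\{\rho=c\}$ and that $c$ is a regular value of $\rho\circ v_k$. Let $\Delta$ be a disc in the interior of $\Sigma$, and let $S$ be the part of $\Delta$ mapped outside $B_c$. Along the part of $\partial S$ mapped to $\{\rho=c\}$, the outward normal $\nu$ satisfies $v_k^*\lambda(j\nu)=d(\rho\circ v_k)(\nu)\leq 0$. By Stokes' theorem,
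\begin{equation}\label{area}
\int_S v_k^*\omega\leq
\begin{cases}
\int_{\partial\Delta}v_k^*\lambda & \mbox{if } v_k(\partial\Delta)\cap\overline{B}_c=\emptyset,\\
0 & \mbox{if } v_k(\partial\Delta)\subset B_c .
\end{cases}
\end{equation}
In the second case $v_k(\Delta)\subset\overline{B}_c$. The same argument with $e^s$ in place of $\rho$ shows that all the images lie in a fixed set $\{s\leq s_0\}$.

The $v_k$ are equicontinuous on $\Gamma$ by the Sobolev embedding. We prove equicontinuity on the rest of $\Sigma$. Given $\epsilon>0$, choose $c$ so that $B_{3c}$ has diameter less than $\epsilon$ in a fixed metric on $\hat Y$, and $J_k=I$ on $\{c/2\leq\rho\leq 3c\}$ for large $k$. Let $K=\{s\leq s_0\}\setminus B_c$. For each $k$ there are circles parallel to the boundary, in the outer half of $\Gamma$, whose images have uniformly bounded length. By (\ref{area}), the energy of $v_k$ over $v_k^{-1}(K)$ is bounded. By the Courant--Lebesgue argument, around any given point there is a disc $\Delta$, with radius between $\delta$ and $\sqrt\delta$, such that the part of $v_k(\partial\Delta)$ in $K$ has length at most $\ell(\delta)$. Here $\ell(\delta)\to 0$ as $\delta\to 0$, uniformly in $k$.

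If $v_k(\partial\Delta)\subset B_{2c}$, then $v_k(\Delta)\subset B_{3c}$ by (\ref{area}). Otherwise, for small $\delta$, the whole loop lies outside $B_{3c/2}$ and has length at most $\ell(\delta)$. By (\ref{area}), the part of $v_k(\Delta)$ outside $B_{5c/4}$ has area $O(\ell(\delta))$. The monotonicity lemma \cite{Si} and the connectedness of $\Delta$ then confine $v_k(\Delta)$ to within $O(\sqrt{\ell(\delta)})$ of the loop. This proves equicontinuity.

So a subsequence converges uniformly to a continuous map $v$. Where $v\neq o$ in the interior, the convergence is smooth by elliptic regularity. Near $v^{-1}(o)$, $v$ is a continuous map to $\C^N$ which is holomorphic outside its zero set. It is therefore holomorphic by Rad\'o's theorem. Since $v(\Gamma)\subset Y$, there are finitely many passes. Finally $v(z_0)=o$, and Lemma \ref{chern}(i), applied to a small circle around each pass of $v$, shows that $v$ is allowed.
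\end{pf}

\section{Boundary problems}

Let $\cL=W^{1-1/p,p}(\partial\Sigma,Y)$ be the Banach manifold of boundary values. In this section $u$ is a minimal $J$-disc and $\cS$ is its stratum.

\begin{definition}
A boundary problem at $u$ consists of separable Banach spaces $T,\cE$ and a smooth map $\Psi$ from a neighborhood of $(u|_{\partial\Sigma},0)$ in $\cL\times T$ to $\cE$, such that
\begin{equation}
\Phi(v,t)=\Psi(v|_{\partial\Sigma},t)
\end{equation}
vanishes at $(u,0)$ and $d\Phi:T_u\cS\oplus T\to\cE$ is an isomorphism.
\end{definition}

Boundary problems exist. The restriction map $T_u\cS\to T\cL$ is injective by unique continuation. In a trivialization over $\Sigma$, its composition with the Cauchy projection is Fredholm, because $D_u$ is a compact perturbation of $\bar\partial$. Hence it has a bounded left inverse $R$. In a chart of $\cL$ centered at $u|_{\partial\Sigma}$, $R$ is a boundary problem with $T=0$ and $\cE=T_u\cS$.

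An {\em $r$-modification} of $J$ is an admissible structure $J^*$, of either kind, which equals $J$ on $\{s\geq -r\}$. Any two $r$-modifications of the same kind are joined by a smooth path of $r$-modifications which are standard on a common neighborhood of $o$. All our paths will be of this sort. If $r_k\to\infty$, any sequence of $r_k$-modifications converges to $J$.

Fix a boundary problem and a closed collar $\Gamma$ of $\partial\Sigma$ which contains no pass of $u$. Let $\cU_\epsilon(J^*)$ be the set of pairs $(v,t)$ such that $v$ is an allowed $J^*$-disc and
\begin{equation}\label{nbhd}
v|_\Gamma=\exp_u\xi,\qquad \|\xi\|_{W^{1,p}(\Gamma)}+\|t\|\leq\epsilon .
\end{equation}
Its {\em frontier} is the subset where equality holds. We always take $r$ so large that $J^*=J$ near all these collars $v(\Gamma)$.

\begin{lemma}\label{fred}
The following hold for all small $\epsilon$, independently of the modification.

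(i) At each $(v,t)\in\cU_\epsilon(J^*)$, the map $\Phi$ on the product of the stratum of $v$ with $T$ is Fredholm of index $-2\ex(v)$.

(ii) Let $J_k$ be $r$-modifications converging to $J^*$. Let $(v_k,t_k)\in\cU_\epsilon(J_k)$, and suppose that $\Phi(v_k,t_k)$ converges. Then a subsequence converges to a point of $\cU_\epsilon(J^*)$, in the sense that $v_k$ converges as in Lemma \ref{interior} and in $W^{1,p}(\Gamma)$, and $t_k$ converges in $T$.

The same holds, with a uniform $\epsilon$, along a smooth path of boundary problems at $u$.
\end{lemma}

\begin{pf}
The operator
$$\bD(\eta,t)=\big(D_u\eta,\ d\Psi(\eta|_{\partial\Sigma},t)\big)$$
on $W^{1,p}(\Sigma,\tilde u^*TX)\oplus T$ is surjective. Its kernel has dimension equal to the codimension of $\cS$. So there is an operator $Q$ of finite rank with
\begin{equation}\label{est}
\|\eta\|+\|t\|\leq C\|\bD(\eta,t)\|+\|Q(\eta,t)\| .
\end{equation}
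Choose a cut-off function $\psi$ which equals $1$ near $\partial\Sigma$ and vanishes near the inner boundary of $\Gamma$ and outside $\Gamma$.

We prove (ii) first. Write $v_k|_\Gamma=\exp_u\xi_k$. Pass to a subsequence as in Lemma \ref{interior}, along which $Q(\psi\xi_k,t_k)$ also converges. The $\xi_k$ converge in $W^{1,p}$ away from $\partial\Sigma$. Put $\eta=\psi(\xi_k-\xi_l)$ and $t=t_k-t_l$. On the ball (\ref{nbhd}), the derivatives of the Cauchy--Riemann operator and of $\Psi$ differ from their values at the center by $O(\epsilon)$. Subtracting the equations for $k$ and $l$, we get
$$\|\bD(\eta,t)\|\leq C'\epsilon(\|\eta\|+\|t\|)+o(1)\qquad (k,l\to\infty).$$
If $CC'\epsilon<1$, then (\ref{est}) shows that $(\xi_k,t_k)$ is a Cauchy sequence.

For (i), let $\bD_v$ be the analogous operator at $(v,t)$. Identify the two pull-back bundles over $\Gamma$. There $\bD_v$ differs from $\bD$ by $O(\epsilon)$. Deform it linearly, with a cut-off, to an operator which agrees with $\bD$ near $\partial\Sigma$. The estimate (\ref{est}) for $\psi\eta$ and the interior elliptic estimate show that the operators remain semi-Fredholm, so the index does not change. By excision and Lemma \ref{chern}(ii),
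$$\operatorname{ind}\bD_v=\operatorname{ind}\bD+2w(u)-2w(v).$$
Now $\operatorname{ind}\bD$ is the codimension of $\cS$. Subtracting the codimension (\ref{codim}) of the stratum of $v$, we obtain $2\ex(u)-2\ex(v)=-2\ex(v)$.

The constants are uniform along a compact path, which gives the last statement.
\end{pf}

\section{Good discs}

If $v_k\to v$ uniformly in $\hat Y$, the lifts $\tilde v_k$ need not converge to $\tilde v$, since spheres may bubble off in $E$. The types of the passes can then change in the limit. In this section we show that this is rare when the limit is minimal.

\begin{definition}
A pass $z$ of a minimal disc $u$ is good if the following holds. Let $\Delta$ be a closed disc around $z$ which contains no other pass and is mapped into the standard region. Let $v_k:\Delta\to Z$ be allowed holomorphic discs converging uniformly to $u|_\Delta$. Then for large $k$, $v_k$ has exactly one pass, of the same type as $z$, and $\tilde v_k\to\tilde u|_\Delta$ uniformly. A disc is good if it is minimal and all its passes are good.
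\end{definition}

This is a condition on the germs of $u$ at its passes. If the limit in Lemma \ref{fred}(ii) is good, and the structures are standard of the same kind on a common neighborhood of $o$, then the $v_k$ eventually have the same list of types as the limit and their lifts converge in $W^{1,p}(\Sigma,X)$.

\begin{proposition}\label{thin}
In a stratum of minimal discs, the discs which are not good lie in a countable union of submanifolds of real codimension two. The same holds in the union of the strata along a path of admissible structures.
\end{proposition}

\begin{pf}
Let $\gamma:\Delta\to Z$ be a small minimal disc with one pass, holomorphic on a neighborhood of the closed disc $\Delta$. Its stratum $\cS$ is a complex Banach manifold near $\gamma$. Let $H$ be the Banach algebra of holomorphic functions of class $W^{1,p}$ on $\Delta$. Consider the following property of $\gamma'\in\cS$.
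\begin{quote}
$(*)$ Every sequence of allowed discs converging to $\gamma'$ in $H^N$ eventually lies in $\cS$, and converges to $\gamma'$ in $\cS$.
\end{quote}
We first show that, near $\gamma$, $(*)$ holds outside the zero set of a nonzero holomorphic function.

\smallskip
{\em Step 1: finitely many equations.} Put $c=N-n$, and let $f=(f_1,\dots,f_c)$ consist of general linear combinations of generators of the ideal of $Z$. Then $df$ has rank $c$ along the real analytic curve $\gamma(\partial\Delta)$. If $v\in H^N$ is close to $\gamma$ and $f\circ v=0$, then $v(\partial\Delta)\subset Z$, and so $v(\Delta)\subset Z$ by the maximum principle.

The germs of holomorphic functions along $\Delta$ form a principal ideal domain. By the Smith normal form, $df(\gamma):H^N\to H^c$ has complemented kernel and finite dimensional cokernel. The map $d\pi$ embeds $T_\gamma\cS$ in this kernel with finite codimension, because both spaces consist of the sections of a bundle of rank $n$ over $\Delta$, and $d\pi$ is an isomorphism near $\partial\Delta$. Write the kernel as $T_\gamma\cS\oplus\C^l$. By the implicit function theorem, the discs in $Z$ near $\gamma$ are the common zeros of finitely many holomorphic functions on a submanifold of $H^N$. This submanifold has coordinates $(h,\zeta)\in T_\gamma\cS\oplus\C^l$, given by bounded linear projections of $v-\gamma$.

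Being allowed adds finitely many equations. Choose a holomorphic $n$-form $\varphi$ on $\C^N$ whose restriction to $Z$ has no zero on $\gamma(\partial\Delta)$, and let $\sigma$ generate $mK_Z$. By normality, $g=\varphi^m/\sigma$ is holomorphic on $Z$; extend it to the ambient space. The order of $g\circ v$ is divisible by $m$ at points which are not passes. At a pass of type $\tau$ it is congruent to $-mA(\tau)$ modulo $m$. Let $P_v$ be the monic polynomial with the same zeros as $g\circ v$ in $\Delta$. Its coefficients depend holomorphically on $v$. An unmarked disc is allowed exactly when $P_v$ is an $m$-th power. A marked disc near $\gamma$ is allowed exactly when $v(z_0)=0$ and $P_v$ is a power of $z-z_0$ times an $m$-th power. These are closed algebraic conditions on $v(z_0)$ and $P_v$.

Thus the allowed discs near $\gamma$ are the solutions of
\begin{equation}
G(h,\zeta)=0,
\end{equation}
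where $G$ is holomorphic with values in a finite dimensional space. A neighborhood of $\gamma$ in $\cS$ is a graph over the $h$-coordinate. After translating $\zeta$ we may assume that it is $\{\zeta=0\}$, and that $h$ ranges over a ball.

\smallskip
{\em Step 2: a general fiber is discrete.} By the Cauchy formula, $h$ extends to a bounded affine function of the boundary value. So it is a boundary problem at $\gamma$. By Lemma \ref{fred}(i), it is Fredholm of index at most $0$ on each of the countably many strata of allowed discs near $\gamma$. By the Sard--Smale theorem \cite{Sm}, the analytic set $\{\zeta;\ G(h,\zeta)=0\}$ is countable for some $h$. It is then discrete, and the length
\begin{equation}
\mu(h)=\dim_\C\C\{\zeta\}/(G(h,\cdot))
\end{equation}
is finite.

\smallskip
{\em Step 3: minimal length.} Let $\mu_0$ be the minimum of $\mu$. By Nakayama's lemma, $\mu(h)=\mu_0$ exactly when the ideal $(G(h,\cdot))+(\zeta)^{\mu_0+1}$ has colength at most $\mu_0$. This is a rank condition on a finite matrix with entries holomorphic in $h$. Hence $\mu(h)=\mu_0$ outside the zero set of a minor which is not identically zero.

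Suppose that $\mu(h_0)=\mu_0$ and that $(*)$ fails at $h_0$. Then there are solutions $(h_k,\zeta_k)\to(h_0,0)$ with $\zeta_k\neq0$. Since $\mu(h_k)\geq\mu_0$, the map $G(h_k,\cdot)$ vanishes on a subscheme of length $\mu_0+1$ supported at $\{0,\zeta_k\}$. By compactness of the Hilbert scheme, a subsequence of these subschemes converges to one of length $\mu_0+1$ supported at $0$. The map $G(h_0,\cdot)$ vanishes on it, which contradicts $\mu(h_0)=\mu_0$. This proves our claim about $(*)$.

\smallskip
{\em Step 4: conclusion.} On a ball in a separable Banach space, the zero set of a nonzero holomorphic function lies in countably many smooth complex hypersurfaces. They are the regular zero sets of its iterated derivatives in directions from a countable dense set. If a pass of $u$ is not good, then $(*)$ fails for $u|_\Delta$ for every sufficiently small disc $\Delta$ around it. We may take $\Delta$ with rational center and radius. For each such $\Delta$, countably many of the above neighborhoods cover all the restrictions that occur. By Lemma \ref{strata}, the restriction map is transverse to every complex hypersurface. The preimages are the required submanifolds. The argument is unchanged along a path of structures.
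\end{pf}

\section{The local invariant and its composition law}

For $W=Z$ or $Z'$, let $\Lambda_W$ be the polynomial ring over $\F_2$ with a variable $x_\tau$ for each type of $W$ with $A(\tau)=1$, and a variable $y_\tau$ for each type of $W$ with $A(\tau)=\beta$. A minimal disc $v$ for a structure of kind $W$ defines a monomial
\begin{equation}
[v]=\prod_{\rm marked}y_\tau\prod_{\rm unmarked}x_\tau\ \in\Lambda_W .
\end{equation}
Let $u$ be a good $J$-disc, with a boundary problem $\Phi$.

\begin{lemma}\label{isol}
Let $\epsilon$ be small. Suppose that $J_k$ are $r_k$-modifications with $r_k\to\infty$, that $(v_k,t_k)\in\cU_\epsilon(J_k)$, and that $\Phi(v_k,t_k)\to0$. Then $(v_k,t_k)\to(u,0)$ in the sense of Lemma \ref{fred}(ii). In particular, there are $r$ and $\delta>0$ such that $\|\Phi\|>\delta$ on the frontier of $\cU_\epsilon(J^*)$ for every $r$-modification $J^*$. The constants can be chosen uniformly along a path of boundary problems.
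\end{lemma}

\begin{pf}
By Lemma \ref{fred}(ii), it is enough to show that $(u,0)$ is the only zero of $\Phi$ in $\cU_\epsilon(J)$ for small $\epsilon$. Suppose that there are other zeros $(v_k,t_k)\in\cU_{\epsilon_k}(J)$ with $\epsilon_k\to0$. By Lemma \ref{interior} and unique continuation, $v_k\to u$ uniformly. As $u$ is good, $v_k\to u$ in its stratum. This contradicts the inverse function theorem. The same argument applies along a path.
\end{pf}

Let $J^*$ be an $r$-modification of kind $W$. We call $b\in\cE$ with $\|b\|<\delta$ {\em generic} for $J^*$ if, at every solution $(v,t)\in\cU_\epsilon(J^*)$ of $\Phi=b$, the disc $v$ is good and $d\Phi$ is invertible on its stratum. By Lemma \ref{fred}(i), Proposition \ref{thin} and the Sard--Smale theorem, generic values are dense. For a generic value the solutions are isolated, because they are good and regular. So they are finite in number, by Lemma \ref{fred}(ii). For the same reasons, they persist with the same monomials when $b$ is moved slightly, and no new ones appear. We define
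\begin{equation}\label{nu}
\nu_W(u)=\sum_{\Phi(v,t)=b}[v]\ \in\Lambda_W .
\end{equation}
This is a version of Smale's mod $2$ degree \cite{Sm}.

\begin{proposition}\label{well}
$\nu_W(u)$ is independent of $b$, $J^*$, the constants $\epsilon,r,\delta$, the collar and the boundary problem. It depends on $J$ only near the image of $u$. If $J$ itself is of kind $W$, then $\nu_W(u)=[u]$.
\end{proposition}

\begin{pf}
Consider a path $(J_\theta,\Phi_\theta,b_\theta)$, $0\leq\theta\leq1$, with generic values at the ends. On the union over $\theta$ of the strata, the map $\Phi_\theta(v,t)-b_\theta$ has index $1-2\ex(v)$. It has index $-1$ on the submanifolds of Proposition \ref{thin}. Take a small value which is regular for all these maps, and for their restrictions to the ends. Its preimage consists of good discs and avoids the frontier. By Lemma \ref{fred}(ii) and goodness, the preimage is a compact $1$-manifold with boundary over $\theta=0,1$. The monomial $[v]$ is constant on each component. So the sums (\ref{nu}) at the two ends agree. This proves independence of $b$ and $J^*$, and hence of $r$ and $\delta$.

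We may therefore let $r\to\infty$ and $b\to0$. By Lemma \ref{isol}, all the solutions then approach $(u,0)$. This proves independence of $\epsilon$, of the collar, and of $J$ away from the image of $u$.

Let $L:T_u\cS\oplus T\to\cE$ be the isomorphism $d\Phi$, and let $R$ be as in section 3. The maps
$$\Psi_\theta(\ell,t)=(1-\theta)\Psi(\ell,t)+\theta L(R\ell,t)$$
are boundary problems at $u$, since they all have derivative $L$ on $T_u\cS\oplus T$. The count for $\Psi_1$ is the count for $R$. So every boundary problem gives the same answer. For the last statement, take $J^*=J$ and $b=0$.
\end{pf}

\begin{proposition}[Composition law]\label{comp}
Let $J^*$ be an $r$-modification of either kind, and let $b$ be generic for $J^*$, with solutions $(v_1,t_1),\dots,(v_q,t_q)$. Then for $W=Z$ and for $W=Z'$,
\begin{equation}
\nu_W(u)=\sum_j\nu_W(v_j).
\end{equation}
\end{proposition}

\begin{pf}
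The map $\Phi(v,t_j+t)-b$ is a boundary problem at the good $J^*$-disc $v_j$. Choose the neighborhoods (\ref{nbhd}) for these problems to be disjoint and contained in the neighborhood for $u$. Let $J^{**}$ be an $r'$-modification of $J^*$ of kind $W$, with $r'\geq r$. It is also an $r$-modification of $J$. Let $b'$ be generic for $J^{**}$. If $r'$ is large and $b'$ is close to $b$, then by Lemma \ref{fred}(ii) every solution of $\Phi=b'$ in $\cU_\epsilon(J^{**})$ lies in one of the chosen neighborhoods. The solutions in the $j$-th neighborhood compute $\nu_W(v_j)$, and all the solutions together compute $\nu_W(u)$.
\end{pf}

\begin{proposition}\label{local}
There is a ring homomorphism $\phi:\Lambda_Z\to\Lambda_{Z'}$ such that
\begin{equation}
\nu_{Z'}(u)=\phi([u])
\end{equation}
for every good disc $u$ and every admissible structure of kind $Z$. It preserves the degree in the variables $y_\tau$.
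\end{proposition}

\begin{pf}
We first show that $\nu_{Z'}(u)$ is a product over the passes. If there are no passes, it equals $1$ by Lemma \ref{isol}. Otherwise, let $\Sigma_0=\bigsqcup\Delta_j$ consist of small discs around the passes, and let $\Omega$ be the closure of $\Sigma\setminus\Sigma_0$. Take for $T$ a chart of $\Hol(\Omega,Y)$ at $u|_\Omega$, and put
\begin{equation}\label{cut}
\Phi_0(v,t)=\big(v|_{\partial\Sigma_0}-t|_{\partial\Sigma_0},\ R(t|_{\partial\Sigma})\big)
\end{equation}
for discs $v$ on $\Sigma_0$, the difference being taken in a chart.

The first component of (\ref{cut}) is a submersion on every stratum at its zeros. Indeed, by surjectivity of the linearized operator on $\Sigma$, any jump across $\partial\Sigma_0$ is the jump of a piecewise solution. Adding a global solution makes it tangent to the stratum, by the proof of Lemma \ref{strata}. The zeros of the first component are the discs on $\Sigma$. It follows that $\Phi_0$ is a boundary problem at $u|_{\Sigma_0}$. Moreover, for large $r$ and small $b$, Lemma \ref{isol} identifies the solutions of $\Phi_0=(0,b)$ with those of $R=b$ on $\Sigma$. This identification preserves monomials, goodness and regularity. Hence $\nu_{Z'}(u)=\nu_{Z'}(u|_{\Sigma_0})$. Computing the right side with a product of boundary problems, we get
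\begin{equation}\label{prod}
\nu_{Z'}(u)=\prod_j\nu_{Z'}(u|_{\Delta_j}).
\end{equation}

Next, $\nu_{Z'}$ is locally constant on the good discs of a stratum. If $u'$ is good and close to $u$, then $b=R(u'|_{\partial\Sigma})$ is generic for $J^*=J$, and $u'$ is the only solution. Proposition \ref{comp} gives $\nu_{Z'}(u)=\nu_{Z'}(u')$.

Now take two good passes of the same type, both marked or both unmarked. By (\ref{prod}) we can restrict to arbitrarily small discs around them. These lie in a common standard region, and we rescale their domains to the unit disc. In coordinates adapted to $E$, such a disc has the components $z^{k_i}\cdot(\mbox{unit})$ normal to the $E_i$, and its other components are arbitrary. The locus which enters the definition of a type is connected. Hence the two discs lie in one connected component of the stratum over the standard region. The complement of countably many submanifolds of codimension two in a connected separable Banach manifold is path connected. So the two discs are joined by a path of good discs, and they have the same invariant.

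Good discs with one pass exist for each variable of $\Lambda_Z$, by Proposition \ref{thin}. We define $\phi(x_\tau)$ and $\phi(y_\tau)$ to be their invariants. The formula for $\nu_{Z'}$ follows from (\ref{prod}). Each monomial in (\ref{nu}) has degree one in the $y$-variables if $\Sigma$ is marked, and degree zero otherwise.
\end{pf}

\section{Contact invariance of discrepancies}

\begin{theorem}\label{types}
With $\beta$ as in section 2, $t_Z(\beta)=t_{Z'}(\beta)$.
\end{theorem}

\begin{pf}
Let $\phi':\Lambda_{Z'}\to\Lambda_Z$ be the homomorphism obtained by exchanging $Z$ and $Z'$. Let $u$ be a good disc for a structure of kind $Z$. Apply Proposition \ref{comp} with $J^*$ of kind $Z'$ and $W=Z$. Together with Propositions \ref{well} and \ref{local}, it gives
\begin{equation}
[u]=\nu_Z(u)=\sum_j\nu_Z(v_j)=\phi'\Big(\sum_j[v_j]\Big)=\phi'(\phi([u])).
\end{equation}
So $\phi'\circ\phi$ is the identity, and by symmetry so is $\phi\circ\phi'$. Since $\phi$ preserves the $y$-degree, it restricts to an isomorphism between the polynomial rings in the $x$-variables. It also restricts to a compatible isomorphism between the parts of $y$-degree one. These parts are free modules over those rings, of ranks $t_Z(\beta)$ and $t_{Z'}(\beta)$. Hence the ranks are equal.
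\end{pf}

It remains to pass from types to divisors.

\begin{lemma}\label{val}
Fix a class in $\R/\Z$. If it contains no $A(\tau)$ for a type of $Z$, then $e_Z$ vanishes on it. Otherwise, let $\alpha$ be the least such value. Then
\begin{equation}\label{count}
t_Z(\alpha)=\sum_{q\geq1}e_Z(\alpha/q),
\end{equation}
and $e_Z(\alpha-k)=0$, $e_Z(\alpha+k)=\infty$ for all integers $k\geq1$.
\end{lemma}

\begin{pf}
For a divisor $F$ over $o$ we have
\begin{equation}\label{disc}
A(F)=A_{(X,E)}(F)+\sum_i\ord_F(E_i)A(E_i).
\end{equation}
Here the log discrepancy $A_{(X,E)}(F)$ of the normal crossing pair is a nonnegative integer. It vanishes exactly when $\ord_F$ is a monomial valuation along a stratum of $E$. A pair $(q,F)$ with $q\geq1$ determines a type $\tau$: take $k_i=q\ord_F(E_i)$, and the component containing the generic point of the center of $F$. By (\ref{disc}), $qA(F)-A(\tau)$ is a nonnegative integer, which is zero exactly when $F$ is monomial. Each type arises from exactly one pair with $F$ monomial. This proves (\ref{count}) and the vanishing statements.

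Choose $(q,F)$ with $qA(F)=\alpha$, and a smooth model on which $F$ is a divisor. Along the intersection of $F$ with a general hypersurface, take the weighted blow-up with weight $q$ on $F$ and weight $1$ on the hypersurface. This gives a divisor of log discrepancy $\alpha+1$. Since $n\geq2$, we obtain infinitely many by varying the hypersurface. Repeating the construction with $q=1$ gives infinitely many divisors of log discrepancy $\alpha+k$ for each $k\geq1$.
\end{pf}

\begin{pf}[Proof of Theorem A]
By Theorem \ref{types}, the same classes in $\Q/\Z$ occur for $Z$ and $Z'$. In each of them the least values of $A(\tau)$ agree, and so do the numbers of types attaining them. By Lemma \ref{val}, $e_Z(\alpha)=e_{Z'}(\alpha)$ whenever $\alpha$ is not one of these least values. If it is, then
$$e_Z(\alpha)=t_Z(\alpha)-\sum_{q\geq2}e_Z(\alpha/q),$$
with all terms finite, and likewise for $Z'$. Both functions are supported on $\frac1m\Z_{>0}$. The theorem follows by induction on $\alpha$.
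\end{pf}

\begin{pf}[Proof of Corollary C]
By finite determinacy we may assume that $f$ is a polynomial. Let $\mu\geq2$ be its multiplicity and $Z=\{xy=f(z)\}$. The projection to the coordinates $(x,z)$ is birational, and $K_Z$ is generated by
$$\frac{dx}{x}\wedge dz_1\wedge\dots\wedge dz_{n-1}.$$
Let $D\subset\C^n$ be the union of the coordinate hyperplanes. For a divisor $F$ over the origin of $Z$,
\begin{equation}
A(F)=A_{(\C^n,D)}(F)+\sum_{i=1}^{n-1}\ord_F(z_i)\geq n-1 .
\end{equation}
In particular $Z$ is canonical. Equality holds exactly when $\ord_F$ is the monomial valuation in $(x,z)$ with weights $(a,1,\dots,1)$ for some integer $a$. Then $\ord_F(y)=\mu-a$, so this valuation is centered at the origin of $Z$ exactly when $1\leq a\leq\mu-1$. Thus
$$e_Z(n-1)=\mu-1,$$
which matches the count of families of arcs by Johnson and Koll\'ar \cite{JK}. The same holds for $g$, and the corollary follows from Theorem A.
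\end{pf}

\begin{thebibliography}{BFLN}

\bibitem[AS]{AS} M. Abouzaid and P. Seidel, An open string analogue of Viterbo functoriality, Geom. Topol. 14 (2010).

\bibitem[Br]{Br} E. Brieskorn, Beispiele zur Differentialtopologie von Singularit\"aten, Invent. Math. 2 (1966).

\bibitem[BFLN]{BFLN} N. Budur, J. Fern\'andez de Bobadilla, Q. T. L\^e and H. D. Nguyen, Cohomology of contact loci, J. Differential Geom. 120 (2022).

\bibitem[Dr]{Dr} V. Drinfeld, On the Grinberg--Kazhdan formal arc theorem, arXiv:math/0203263.

\bibitem[EMY]{EMY} L. Ein, M. Musta\c{t}\u{a} and T. Yasuda, Jet schemes, log discrepancies and inversion of adjunction, Invent. Math. 153 (2003).

\bibitem[EL]{EL} J. D. Evans and Y. Lekili, Symplectic cohomology of compound Du Val singularities, Ann. H. Lebesgue 6 (2023).

\bibitem[GK]{GK} M. Grinberg and D. Kazhdan, Versal deformations of formal arcs, Geom. Funct. Anal. 10 (2000).

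\bibitem[JK]{JK} J. M. Johnson and J. Koll\'ar, Arc spaces of $cA$-type singularities, J. Singul. 7 (2013).

\bibitem[KM]{KM} J. Koll\'ar and S. Mori, Birational geometry of algebraic varieties, Cambridge Univ. Press, 1998.

\bibitem[KN]{KN} J. Koll\'ar and A. N\'emethi, Holomorphic arcs on singularities, Invent. Math. 200 (2015).

\bibitem[La]{La} P. Lax, A stability theorem for solutions of abstract differential equations, and its application to the study of the local behavior of solutions of elliptic equations, Comm. Pure Appl. Math. 9 (1956).

\bibitem[LZ]{LZ} C. Li and Z. Zhou, K\"ahler compactification of $\C^n$ and Reeb dynamics, preprint, 2024.

\bibitem[Ma]{Ma} B. Malgrange, Existence et approximation des solutions des \'equations aux d\'eriv\'ees partielles et des \'equations de convolution, Ann. Inst. Fourier 6 (1956).

\bibitem[MS]{MS} D. McDuff and D. Salamon, $J$-holomorphic curves and symplectic topology, 2nd ed., Amer. Math. Soc., 2012.

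\bibitem[Mc1]{Mc1} M. McLean, Reeb orbits and the minimal discrepancy of an isolated singularity, Invent. Math. 204 (2016).

\bibitem[Mc2]{Mc2} M. McLean, Floer cohomology, multiplicity and the log canonical threshold, Geom. Topol. 23 (2019).

\bibitem[MR]{MR} M. McLean and A. Ritter, The McKay correspondence for isolated singularities via Floer theory, J. Differential Geom. 124 (2023).

\bibitem[Mu]{Mu} D. Mumford, The topology of normal singularities of an algebraic surface and a criterion for simplicity, Publ. Math. IH\'ES 9 (1961).

\bibitem[Sh]{Sh} V. V. Shokurov, The nonvanishing theorem, Math. USSR-Izv. 26 (1986).

\bibitem[Si]{Si} J.-C. Sikorav, Some properties of holomorphic curves in almost complex manifolds, in: Holomorphic curves in symplectic geometry, Birkh\"auser, 1994.

\bibitem[Sm]{Sm} S. Smale, An infinite dimensional version of Sard's theorem, Amer. J. Math. 87 (1965).

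\bibitem[Us]{Us} I. Ustilovsky, Infinitely many contact structures on $S^{4m+1}$, Internat. Math. Res. Notices (1999).

\bibitem[Va]{Va} A. N. Varchenko, Contact structures and isolated singularities, Moscow Univ. Math. Bull. 35 (1980).

\bibitem[Xu]{Xu} C. Xu, Finiteness of algebraic fundamental groups, Compos. Math. 150 (2014).

\end{thebibliography}

\end{document}
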